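\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,xspace,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\congest}{\textsc{Congest}\xspace}
\newcommand{\clique}{\textsc{Congested Clique}\xspace}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\polylog}{\mathrm{polylog}}

\title{Classical Distributed Detection of Odd Cliques\\ Is Easier than Listing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Listing all $p$-cliques of an $n$-node graph takes $\tilde\Theta(n^{1-2/p})$ rounds in both the \congest and the \clique model. Quantum algorithms can detect a $p$-clique faster than this for most $p$. Classically, however, the best detection algorithms for every $p\ge4$ have been the listing algorithms.

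We show that for every odd $p\ge5$ there is an $\eps_p>0$ such that $p$-clique detection takes $O(n^{1-2/p-\eps_p})$ rounds in the classical \congest model. In the \clique model, the same bound holds for deterministic exact counting. Detection is therefore polynomially easier than listing for all these cliques, without quantum communication.

Our main tool is a way of sending the nodes linear combinations of parts of the graph, so that their work is governed by the integral edge cover number of the clique instead of the fractional one. The two numbers differ exactly when $p$ is odd. The constants $\eps_p$ are tiny, and even cliques remain open.

We also move the circuit-complexity barrier for clique detection in \congest from $n^{3/5}$ down to $n^{1/2}$, where it meets the known lower bound.
\end{abstract}

\section{Introduction}

\paragraph{Distributed clique detection.}
In the \congest model, the $n$ nodes of a graph $G=(V,E)$ communicate in synchronous rounds, sending one \emph{word} of $O(\log n)$ bits over each edge in each round. In the \clique model the input is the same, but every two nodes can exchange a word in each round. Fix a constant $p$. In \emph{$K_p$-detection}, some node must accept if and only if $G$ contains a $p$-clique. In \emph{$K_p$-listing}, every $p$-clique must be output by some node.

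Listing is well understood. Dolev, Lenzen and Peled~\cite{DLP12} solved it in $\tilde O(n^{1-2/p})$ rounds of the \clique. The same bound was later reached in \congest~\cite{CS19,CCGL21}, and it is optimal up to logarithmic factors in both models~\cite{FGKO18}.

The listing lower bound counts the information in the output, so it says nothing about detection. There, the best lower bound for $p\ge4$ is $\tilde\Omega(\sqrt n)$ in \congest, due to Czumaj and Konrad~\cite{CK20}. Hence $K_4$-detection in \congest is as hard as listing. The complexity of detection for larger cliques is an open problem in both models~\cite[Section~3]{Survey}.

\paragraph{Quantum speedups.}
With quantum messages, detection is known to be easier than listing. Izumi, Le Gall and Magniez~\cite{ILM20} showed this for triangles. Censor-Hillel, Fischer, Le Gall, Leitersdorf and Oshman~\cite{CFLLO22} then obtained $\tilde O(n^{1-2/(p-1)})$ rounds for $p\ge4$ in the quantum \clique and for $p\ge7$ in quantum \congest. We know of no earlier classical algorithm that beats listing by a polynomial factor for any $p\ge4$, in either model.

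\paragraph{Our results.}
We give such algorithms for all odd $p\ge5$. Below, ``with high probability'' (w.h.p.) means with probability $1-1/\mathrm{poly}(n)$.

\begin{theorem}\label{th:congest}
For every odd $p\ge5$ there are a constant $\eps_p>0$ and a classical algorithm that solves $K_p$-detection w.h.p.\ in $O(n^{1-2/p-\eps_p})$ rounds of the \congest model.
\end{theorem}

\begin{theorem}\label{th:clique}
For every odd $p\ge5$ there are a constant $\eps_p>0$ and a deterministic algorithm that counts the $p$-cliques of $G$ exactly in $O(n^{1-2/p-\eps_p})$ rounds of the \clique model.
\end{theorem}

Theorem~\ref{th:clique} extends to counting the copies, or the induced copies, of any $p$-node graph, and to computing the minimum weight of a $p$-clique (see Theorem~\ref{th:sums}).

These theorems have two limitations. First, our proofs give only $\eps_p=p^{-O(p)}$, which we have not tried to optimize. Second, they say nothing about even $p$. Proposition~\ref{prop:even} shows that the schemes we use cannot give any saving there.

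Our last result concerns lower bounds. It was shown in~\cite{CFLLO22} that a \congest lower bound of $\Omega(n^{3/5+\eps})$ for $K_p$-detection would imply circuit lower bounds beyond current techniques. We lower this threshold to the exponent of Czumaj and Konrad.

\begin{theorem}\label{th:barrier}
Let $p\ge4$ and $\eps>0$. If $K_p$-detection requires $\Omega(n^{1/2+\eps})$ rounds in \congest, then for every $0<\zeta<\eps/5$, $K_p$-detection on lists of $N$ edges has no Boolean circuits of constant fan-in and fan-out with $O(N^{1+\zeta})$ wires and depth $O(N^{\zeta})$.
\end{theorem}

Table~\ref{tab} compares these results with earlier ones.

\begin{table}[h]\centering
\caption{Classical bounds for $p$-cliques, for odd $p\ge5$.}\label{tab}
\begin{tabular}{|l|l|l|l|}\hline
Problem & Model & Previous & This paper\\ \hline\hline
Listing & both & $\tilde\Theta(n^{1-2/p})$ \cite{DLP12,FGKO18,CCGL21} & \\ \hline
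Detection, counting & \clique & $\tilde O(n^{1-2/p})$ \cite{DLP12} & $O(n^{1-2/p-\eps_p})$\\ \hline
Detection & \congest & $\tilde O(n^{1-2/p})$ \cite{CCGL21}, $\tilde\Omega(\sqrt n)$ \cite{CK20} & $O(n^{1-2/p-\eps_p})$\\ \hline
Lower-bound barrier & \congest & $n^{3/5+\eps}$ \cite{CFLLO22} & $n^{1/2+\eps}$\\ \hline
\end{tabular}
\end{table}

\paragraph{Overview of our main technique.}
Split $V$ into classes, and call the set of edges between two classes a \emph{block}. Listing algorithms assign each $p$-tuple of classes to a node, which collects the corresponding blocks. A node that holds $S$ blocks can serve only $O(S^{p/2})$ tuples. The exponent $p/2$ is the fractional edge cover number of $K_p$, and it is the source of the bound $n^{1-2/p}$.

We instead send a node $S$ \emph{sketches} for each edge of $K_p$. A sketch is a linear combination of many blocks. The node uses the same sketch for many tuples, although these tuples need different blocks from it. For each tuple it evaluates a polynomial on the relevant sketches. The result is corrupted by the unwanted blocks, but the corruption cancels when the results of several nodes are added with suitable weights. The nodes thus obtain additive shares of the answer, which suffices for counting but not for listing.

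The cancellation works whenever every \emph{integral} edge cover of $K_p$ determines which of its tuples the node is working on. For odd $p$ an edge cover has at least $(p+1)/2$ edges. Using a Reed--Solomon code, a node can then serve $S^{(p+1)/2}$ tuples. We apply this gain to a small fraction of the digits of the class names.

In \congest the bandwidth shrinks with the number of edges, while linear combinations of sparse blocks are dense. We therefore sketch the \emph{edge lists} of the blocks. Writing each edge as $r$ digits in unary costs a factor $n^{O(1/r)}$ and makes adjacency a polynomial of degree $r$. Our schemes save a factor $n^{\Omega(1/\log D)}$ for polynomials of degree $D$. Since $D=O(r)$, the saving wins when $r$ is a large constant.

\paragraph{Review of prior works and of the ideas we use.}
For triangles, fast matrix multiplication beats listing in the \clique~\cite{CKKLPS19}. The usual reduction from larger cliques to matrix multiplication~\cite{NP85} creates matrices that are too large to communicate. For triangle detection in \congest, see~\cite{DW26} and the references there. The recent sequential algorithms for APSP~\cite{AV26} and hypercliques~\cite{ALPPW26} bound time and not communication, and we do not use them.

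Recovering the value of a polynomial from its values along a line is the idea behind instance hiding~\cite{BF90} and Lagrange coded computing~\cite{YLRKSA19}. Packing several triangles into a product of sums and cancelling the cross terms goes back to Pan's trilinear aggregation~\cite{Pan78}. Our warm-up is in that spirit, and its incidence pattern is the four-plane multijoints example of Yu and Zhao~\cite{YZ23}. Letting each party see only part of a table is in the style of the protocols of Pudl\'ak, R\"odl and Sgall~\cite{PRS97}.

Section~\ref{sec:congest} follows~\cite{EFFKO19,CCGL21} in its use of expander decompositions, heavy and light nodes, and separate partitions inside and outside a cluster. Our processors correspond to the computation units of~\cite{CFLLO22}. The circuit simulation in Section~\ref{sec:barrier} follows~\cite{DKO14,EFFKO19}.

\paragraph{Organization of the paper.}
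Section~\ref{sec:schemes} constructs the sketching schemes. Section~\ref{sec:clique} turns them into a communication procedure and proves Theorem~\ref{th:clique}. Section~\ref{sec:congest} proves Theorem~\ref{th:congest}, and Section~\ref{sec:barrier} proves Theorem~\ref{th:barrier}. Throughout, $V=[n]=\{1,\dots,n\}$, and hidden constants may depend on $p$.

\section{Sketching Schemes for Cliques}\label{sec:schemes}

Fix $h\ge3$. We call the elements of $[h]$ \emph{positions}, and let $\cE$ be the set of pairs of positions. For $x\in[a]^h$ and $e=\{i<j\}\in\cE$, write $x_e=(x_i,x_j)$.

An \emph{array} $X$ assigns a vector $X[s]$ to each $s\in[a]^2$. A \emph{sketch} is an integer vector $\ell$ indexed by $[a]^2$, and its value on $X$ is $\ell(X)=\sum_s\ell(s)X[s]$. We write $\langle s\rangle$ for the sketch whose value is $X[s]$.

\begin{definition}\label{def:scheme}
An \emph{$(a,R,S)$-scheme of degree $D$} gives each of $R$ processors at most $S$ sketches for every $e\in\cE$. For every $x\in[a]^h$ it also specifies a list of \emph{terms} $(\gamma,\pi,(\ell_e)_{e\in\cE})$, where $\gamma$ is rational, $\pi$ is a processor, and $\ell_e$ is one of the sketches of $\pi$ for $e$. We require that
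\begin{equation}\label{eq:scheme}
f\big((X_e[x_e])_{e\in\cE}\big)=\sum_{\text{terms of }x}\gamma\, f\big((\ell_e(X_e))_{e\in\cE}\big)
\end{equation}
for all arrays $X_e$ of rational vectors, of any common length, and all homogeneous polynomials $f$ of degree $D$.
\end{definition}

The partition of~\cite{DLP12} is a scheme with $RS^{h/2}=a^h$. Our goal is to make $RS^{h/2}$ polynomially smaller than $a^h$. One example of constant size is enough, because schemes multiply.

\begin{lemma}\label{lem:product}
An $(a,R,S)$-scheme and an $(a',R',S')$-scheme of degree $D$ yield an $(aa',RR',SS')$-scheme of degree $D$.
\end{lemma}
\begin{proof}
Use the index set $[a]\times[a']$, and give processor $(\pi,\pi')$ the tensor products $\ell\otimes\ell'$ of the sketches of $\pi$ and $\pi'$. For a tuple $(x,x')$, apply the first scheme to the arrays $X_e[\,\cdot\,,x'_e]$. To each resulting term, apply the second scheme with the arrays $s'\mapsto\ell_e(X_e[\,\cdot\,,s'])$. This gives \eqref{eq:scheme} with terms $(\gamma\gamma',(\pi,\pi'),(\ell_e\otimes\ell'_e)_e)$.
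\end{proof}

\subsection{Warmup: Four Triangles from Two Sketches per Edge}

Let $h=3$. Name a processor by four integers $(w_0,w_1,w_2,w_3)$, and let it work on the triples
\[
(w_1,w_2,w_3),\qquad(w_0,w_3,w_2),\qquad(w_3,w_0,w_1),\qquad(w_2,w_1,w_0).
\]
For the pair $\{2,3\}$ it receives two sketches,
\[
w_0\langle w_2,w_3\rangle+w_1\langle w_3,w_2\rangle\qquad\text{and}\qquad w_2\langle w_0,w_1\rangle+w_3\langle w_1,w_0\rangle .
\]
The other pairs are treated symmetrically. For the first triple, the processor uses the first sketch above, together with $w_0\langle w_1,w_3\rangle+w_2\langle w_3,w_1\rangle$ for $\{1,3\}$ and $w_0\langle w_1,w_2\rangle+w_3\langle w_2,w_1\rangle$ for $\{1,2\}$.

Each of these three sketches is $w_0$ times the wanted block, plus something independent of $w_0$. The value of $f$ on them is therefore a polynomial in $w_0$, and its coefficient of $w_0^D$ is the wanted value. That coefficient is a linear combination of the values at $D+1$ processors that differ only in $w_0$.

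So a processor serves $4$ triples with $2$ sketches per pair, whereas $2$ blocks per pair serve at most $2^{3/2}$ triples. Each triple now needs $D+1$ processors. We will amortize this overhead by using the same interpolation for many digits at once.

\subsection{The Construction}

\begin{lemma}\label{lem:scheme}
For every odd $h\ge3$ there is a constant $c_h>0$ with the following property. For every $D\ge2$ there is an $(a,R,S)$-scheme of degree $D$ with $a\ge2$,
\[
R\ge a^2\qquad\text{and}\qquad RS^{h/2}\le a^{h-\eta},\qquad\text{where } c_h/\log D\le\eta\le1 .
\]
\end{lemma}

\begin{proof}
Let $g$ be the smallest prime with $g\ge\binom h2$, and let $\kappa=g^{(h+1)/2}$. Let $k$ be the least positive integer with $g^{k/4}\ge3(Dk+1)$, so that $k=O(\log D)$. Put $q=Dk$ and $M=\kappa qk$.

\paragraph{Owners.}
Let $K$ be the additive group of polynomials over $\mathbb F_g$ of degree at most $(h-1)/2$. Then $|K|=\kappa$. Choose distinct points $\xi_e\in\mathbb F_g$ for $e\in\cE$, and let
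\[
H_e=\{z\in K: z(\xi_e)=0\}.
\]
This is a subgroup of index $g$.

A nonzero $z\in K$ has at most $(h-1)/2$ roots, so the pairs $e$ with $z\in H_e$ cover at most $h-1$ positions. Fix an uncovered position $o(z)$, called the \emph{owner} of $z$. Thus
\begin{equation}\label{eq:owner}
z\ne0\ \text{ and }\ o(z)\in e\quad\Longrightarrow\quad z\notin H_e .
\end{equation}
Also set $o(0)=1$.

\paragraph{Tuples as tables.}
Let $A=K\times\mathbb Z_M^{K\setminus\{0\}}$. An element of $A$ has one coordinate for each $z\in K$. Coordinate $0$ lies in $K$ and the others lie in $\mathbb Z_M$.

In a tuple $x\in A^h$, call coordinate $z$ of $x_{o(z)}$ \emph{active}, for each $z\in K$. The remaining coordinates form the \emph{passive part} $\rho$ of $x$. The active coordinates make up one element of $A$, so there are $|A|^{h-1}$ passive parts.

A \emph{table} is a function $w:K\to\mathbb Z$. For $y\in K$, a table $w$ and a passive part $\rho$, let $x[y,w,\rho]$ be the tuple with passive part $\rho$ whose active coordinate $0$ is $y$ and whose active coordinate $z\neq0$ is $w(y+z)\bmod M$. By \eqref{eq:owner},
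\begin{equation}\label{eq:blind}
\text{the pair $x[y,w,\rho]_e$ does not depend on the entries of $w$ on the coset $y+H_e$.}
\end{equation}

Conversely, every $x\in A^h$ equals $x[y,v,\rho]$ for a unique $y$, a unique $\rho$, and a unique table $v:K\to\{0,\dots,M-1\}$ whose entries sum to $0$ modulo $M$. Indeed, $x$ determines all entries of $v$ except $v(y)$, and the sum condition determines $v(y)$.

For $0\le t\le q$, let $\cT_t$ be the set of all tables $v+t\mathbf 1_y$ with $v$ as above and $y\in K$. Here $\mathbf 1_y$ is the indicator function of $y$. A table in $\cT_t$ has sum $t$ modulo $M$. Its entries lie in $\{0,\dots,M-1\}$, except possibly one, which lies in $\{M,\dots,M+t-1\}$. Therefore $|\cT_0|=M^{\kappa-1}$ and
\begin{equation}\label{eq:count}
|\cT_t|\le M^{\kappa-1}+\kappa\, t\,M^{\kappa-2}\le(1+1/k)\,M^{\kappa-1}.
\end{equation}

\paragraph{Sketches for one digit.}
For a table $w$, a passive part $\rho$, a pair $e$ and a coset $Y$ of $H_e$, define the sketch
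\[
\ell_e(w,\rho,Y)=\sum_{y'\in Y}w(y')\,\big\langle x[y',w,\rho]_e\big\rangle .
\]
For fixed $w$, $\rho$ and $e$, there are $g$ such sketches.

Let $x=x[y,v,\rho]$ and $Y=y+H_e$. The tables $v+t\mathbf 1_y$ and $v$ differ only at $y$, and $y\in y'+H_e$ for every $y'\in Y$. By \eqref{eq:blind}, the two tables therefore select the same blocks in the sum above. Only the coefficient of the summand $y'=y$ changes, so
\begin{equation}\label{eq:line}
\ell_e(v+t\mathbf 1_y,\rho,Y)=t\,\langle x_e\rangle+\ell_e(v,\rho,Y).
\end{equation}

\paragraph{The scheme.}
The index set is $A^k$, so $a=|A|^k$. A processor is a sequence
\[
\big(t;\,(w^1,\rho^1),\dots,(w^k,\rho^k)\big)\qquad\text{with }0\le t\le q\text{ and }w^1,\dots,w^k\in\cT_t,
\]
where the $\rho^i$ are passive parts. Its sketches for $e$ are the tensor products $\bigotimes_{i=1}^k\ell_e(w^i,\rho^i,Y^i)$, over all cosets $Y^1,\dots,Y^k$ of $H_e$. Hence $S=g^k$.

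View a tuple $x\in(A^k)^h$ as $k$ tuples $x^i=x[y^i,v^i,\rho^i]\in A^h$. For each $t$, consider the processor with $w^i=v^i+t\mathbf 1_{y^i}$ and these $\rho^i$. Let $\ell_e^{(t)}$ be its sketch for $e$ with $Y^i=y^i+H_e$. By \eqref{eq:line}, $\ell_e^{(t)}$ is a polynomial in $t$ of the form
\[
\ell_e^{(t)}=t^k\langle x_e\rangle+(\text{terms of lower degree in }t).
\]
Now let $f$ be homogeneous of degree $D$. Then $f\big((\ell_e^{(t)}(X_e))_e\big)$ is a polynomial in $t$ of degree at most $q=Dk$, and its coefficient of $t^q$ is $f\big((X_e[x_e])_e\big)$. Taking the $q$-th finite difference gives
\[
f\big((X_e[x_e])_e\big)=\sum_{t=0}^{q}\frac{(-1)^{q-t}}{q!}\binom qt\,f\big((\ell_e^{(t)}(X_e))_e\big).
\]
This is \eqref{eq:scheme}.

\paragraph{Complexity.}
Since $|A|=\kappa M^{\kappa-1}$, inequality \eqref{eq:count} gives
\[
R\le(q+1)\Big((1+1/k)\,\frac{|A|^h}{\kappa}\Big)^k\le3(Dk+1)\,\frac{a^h}{\kappa^k}.
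\]
The processors with $t=0$ alone number $a^h/\kappa^k\ge a^{h-1}\ge a^2$. As $\kappa=g^{h/2}\cdot g^{1/2}$, the choice of $k$ yields
\[
RS^{h/2}\le3(Dk+1)\,g^{-k/2}a^h\le g^{-k/4}a^h=a^{h-\eta},\qquad\text{where }\eta=\frac{\log g}{4\log|A|}.
\]
Finally, $g\le|A|\le M^\kappa$, and $\log M=O(\log D)$ for fixed $h$. This gives the bounds on $\eta$.
\end{proof}

\subsection{Even Cliques}

The assumption that $h$ is odd cannot be dropped.

\begin{proposition}\label{prop:even}
If $h$ is even, then every $(a,R,S)$-scheme of degree $D\ge h/2$ has $RS^{h/2}\ge a^h$.
\end{proposition}
\begin{proof}
Let $\cE_0\subseteq\cE$ be a perfect matching of $[h]$. Take $X_e[s]=(\chi_{e,s},1)$, where the $\chi_{e,s}$ are variables. Let $f$ be the product of the first coordinates of its arguments in $\cE_0$, multiplied by the $(D-h/2)$-th power of one second coordinate.

By \eqref{eq:scheme}, each of the $a^h$ distinct monomials $\prod_{e\in\cE_0}\chi_{e,x_e}$ is a linear combination of products $\prod_{e\in\cE_0}\ell_e(\chi_e)$ whose sketches all belong to one processor. There are at most $RS^{h/2}$ such products.
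\end{proof}

\section{Counting Odd Cliques in the \clique Model}\label{sec:clique}

An \emph{exchange of load $L$} is a step in which every processor sends and receives at most $L$ words, with arbitrary destinations. In the \clique it takes $O(1+L/n)$ rounds, deterministically, by Lenzen's routing scheme~\cite{Lenzen13}.

\subsection{Sketching Lists of Records}

The next lemma is the only way in which our algorithms use Section~\ref{sec:schemes}. Its input has $O(\Lambda a^2)$ records. Partitioning them among $R$ processors as in~\cite{DLP12} would have load $\Lambda a^2R^{-2/h}$.

\begin{lemma}\label{lem:lists}
Fix an odd $h\ge3$ and constants $c\ge1$ and $0<\delta<1$. There is an $\eps\in(0,\delta/3]$ such that for all large $n$ there are integers $a$ and $R$, with
\[
a=\Theta(n^\delta),\qquad a\le n^\delta,\qquad a^2\le R\le a^h,
\]
for which the following holds.

Let $R\le\Lambda\le n^{O(1)}$, and let $U$ be a universe of at most $n^c$ \emph{records}. For each $e\in\cE$ and $s\in[a]^2$, let $\cL_e[s]\subseteq U$ be a list of at most $\Lambda$ distinct records. Suppose that $R$ processors hold these lists, $O(1)$ lists each. Suppose also that they all know a function $\Psi:U^{\cE}\to\mathbb Z$ with $|\Psi|\le n^{O(1)}$. Then one processor can learn
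\[
Z=\sum_{x\in[a]^h}\ \sum_{\sigma\in\prod_e\cL_e[x_e]}\Psi(\sigma)
\]
deterministically, using three exchanges of load $O(\Lambda a^2R^{-2/h}n^{-\eps})$. Moreover, $a^2R^{-2/h}n^{-\eps}=\Omega(1)$.
\end{lemma}

\begin{proof}
For an integer $r$, let $D=r\binom h2$, and let $\eta\ge c_h/\log D$ be given by Lemma~\ref{lem:scheme}. Since $r/\log r\to\infty$, we can fix a constant $r$ with $c/r\le\delta\eta/h$. Set $\eps=\delta\eta/h$.

By Lemma~\ref{lem:product}, take the largest power of the scheme of Lemma~\ref{lem:scheme} that has $a\le n^\delta$. It satisfies $a=\Theta(n^\delta)$, $R\ge a^2$ and $RS^{h/2}\le a^{h-\eta}$. It is a product of $O(\log n)$ copies of a fixed scheme. Hence its sketch entries, its number of terms, and the numerators and common denominator of its weights $\gamma$ are all bounded by $n^{O(1)}$.

\paragraph{Encoding.}
Write each record $\tau\in U$ as $r$ digits $\tau_1,\dots,\tau_r$ in base $B=\lceil n^{c/r}\rceil=O(n^\eps)$. Encode a list as a $0/1$ vector $X$ of length $N=\Lambda rB$. The entry $X(l,i,b)$ is $1$ if the list has an $l$-th record and the $i$-th digit of that record is $b$. The polynomial
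\[
\chi_\tau(X)=\sum_{l=1}^{\Lambda}\prod_{i=1}^rX(l,i,\tau_i)
\]
is homogeneous of degree $r$. On an encoded list, it equals $1$ if $\tau$ is in the list and $0$ otherwise.

Let $X_e[s]$ be the encoding of $\cL_e[s]$. Then $Z=\sum_xf\big((X_e[x_e])_e\big)$, where
\[
f\big((X_e)_e\big)=\sum_{\sigma\in U^{\cE}}\Psi(\sigma)\prod_{e\in\cE}\chi_{\sigma_e}(X_e).
\]
The polynomial $f$ is homogeneous of degree $D$.

\paragraph{Communication.}
Split the $N$ coordinates into $R$ slices, one per processor. Since $N\ge R$, each slice can have size at most $2N/R$.
\begin{enumerate}
\item Each processor receives its slice of all the vectors $X_e[s]$. The load is $O(N+a^2N/R)=O(N)$.
\item Sketches act on each coordinate separately. Each processor therefore computes its slice of the value of every sketch, and sends it to the processor that has that sketch. The load is $O(SN)$.
\item Each processor adds up $\gamma f\big((\ell_e(X_e))_e\big)$ over all terms that name it, for all $x$. It sends this sum to the first processor. The load is $O(R)=O(N)$.
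\end{enumerate}
By \eqref{eq:scheme}, the sums add up to $Z$. All numbers fit in $O(1)$ words. Finally,
\[
1\le SB\le a^2R^{-2/h}\cdot a^{-2\eta/h}B=O\big(a^2R^{-2/h}n^{-\eps}\big).
\]
This bounds the load $O(SN)=O(\Lambda SB)$ and proves the last claim.
\end{proof}

\subsection{Sums over $p$-Tuples}

\begin{theorem}\label{th:sums}
Fix an odd $p\ge5$ and a constant $c$. Suppose that each ordered pair of nodes $(u,u')$ has a label $\lambda(u,u')$, known to $u$, from a set of size at most $n^c$. Let $\Phi$ be an integer-valued function known to all nodes, with $|\Phi|\le n^{O(1)}$. There is an $\eps>0$, depending only on $p$ and $c$, such that
\[
\sum_{u_1,\dots,u_p\in V}\Phi\big(u_1,\dots,u_p;(\lambda(u_i,u_j))_{i<j}\big)
\]
can be computed deterministically in $O(n^{1-2/p-\eps})$ rounds of the \clique.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:lists} with $h=p$, $\delta=1/(4p)$, and records of the form $(u,u',\lambda(u,u'))$. Then $R\le n^{1/4}$. Let $b=\lfloor(n/R)^{1/p}\rfloor$. Split $V$ into classes $V_{J,s}$, for $J\in[b]$ and $s\in[a]$, each of size at most $\lceil n/(ba)\rceil$.

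Assign to each \emph{box} $(J_1,\dots,J_p)\in[b]^p$ its own group of $R$ nodes. In this group, for $e=\{i<j\}$, the list $\cL_e[s,s']$ consists of the records of all pairs in $V_{J_i,s}\times V_{J_j,s'}$. We may take $\Lambda=\lceil n/(ba)\rceil^2$, which is at least $R$.

Each node of a group receives $O(1)$ lists, since $R\ge a^2$. Each node sends each of its $n$ records to $O(b^{p-2})$ nodes, and $b^{p-2}\le(n/R)^{1-2/p}\le n^{1-2/p}/a$.

Define $\Psi(\sigma)$ as follows. If there are nodes $u_1,\dots,u_p$ such that $\sigma_{\{i,j\}}=(u_i,u_j,\lambda_{ij})$ for all $i<j$, let $\Psi(\sigma)=\Phi(u_1,\dots,u_p;(\lambda_{ij})_{i<j})$. Otherwise let $\Psi(\sigma)=0$. Every $p$-tuple of nodes contributes to the value $Z$ of exactly one box, exactly once. So the desired sum is the total of these values, which one more exchange collects.

All exchanges have load
\[
O\big(\Lambda a^2R^{-2/p}n^{-\eps}+n^{2-2/p}/a\big)=O\big(n^{2-2/p-\eps}\big),
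\]
and hence take $O(n^{1-2/p-\eps})$ rounds.
\end{proof}

Taking the labels to be adjacency bits and $\Phi$ to be their product gives $p!$ times the number of $p$-cliques. This proves Theorem~\ref{th:clique}. Other choices of $\Phi$ count the copies or induced copies of any $p$-node graph. For polynomially bounded integer weights, we can count the cliques of weight below a threshold, and binary search then finds the minimum weight.

\section{Detecting Odd Cliques in the \congest Model}\label{sec:congest}

We first reduce $K_p$-detection to a problem on fully connected processors, and then solve that problem with Lemma~\ref{lem:lists}.

\paragraph{Preliminaries.}
We use expander decomposition and expander routing in the form stated in~\cite[Theorems 2.1 and 2.2]{CCGL21}.

\begin{lemma}[\cite{CS19,GKS17}]\label{lem:expander}
In $O(n^{0.001})$ rounds, w.h.p., the nodes of a graph can be partitioned into clusters with the following properties.
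\begin{enumerate}
\item At most a $1/16$ fraction of the edges join different clusters.
\item Each cluster $C$ induces a subgraph of conductance $1/\polylog(n)$, and hence of diameter $\polylog(n)$.
\item Suppose each $v\in C$ is the source and the destination of at most $L\deg_C(v)$ words, where $L\ge1$ and $\deg_C(v)$ is the number of neighbors of $v$ in $C$. Then the words can be delivered inside $C$ in $L\cdot\polylog(n)$ rounds w.h.p.
\end{enumerate}
\end{lemma}

\subsection{Reducing to a Single Cluster}

\begin{definition}
An instance of the \emph{cluster problem} with bandwidth $d$ has $P$ processors, where $d/32\le P\le32n$ and $Pd\le2n^2$. Each processor holds $O(d\sqrt n)$ edges of a graph $F$ on $V$, and an edge may be held many times. The graph $F$ has at most $16nd$ edges. All processors know a set $W\subseteq V$ that is incident to at most $2Pd$ edges of $F$.

Some processor must accept if $F$ has a $p$-clique with at least two nodes in $W$. None may accept if $F$ has no $p$-clique. An exchange of load $L$ \emph{costs} $1+L/d$.
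\end{definition}

\begin{lemma}\label{lem:reduction}
Let $p\ge3$ and $\Delta\ge\sqrt n$. Suppose that for all $d\ge\Delta$ the cluster problem can be solved w.h.p.\ at total cost $t$. Then $K_p$-detection can be solved w.h.p.\ in $\tilde O(\Delta+t)$ rounds of \congest.
\end{lemma}

\begin{proof}
The algorithm runs in $O(\log n)$ phases, for $m=n^2,n^2/2,n^2/4,\dots$, until $m<1$. A phase starts with a subgraph of $G$ that has at most $m$ edges. It deletes edges until at most $m/2$ remain, and it detects a clique if the deletion destroys any $p$-clique.

Degrees and neighborhoods below refer to the graph at the start of the phase. We write $\vol(W)$ for the sum of the degrees in $W$. Put
\[
d=\max\{\Delta,\ m/(16n)\}\qquad\text{and}\qquad\theta=32\sqrt n .
\]

\paragraph{Low nodes.}
A node is \emph{low} if its degree is at most $d$. If $d=\Delta$, each low node sends its list of neighbors to all its neighbors, and each of them replies with the listed nodes adjacent to it. This takes $O(\Delta)$ rounds and reveals every clique that contains a low node. In this case all edges at low nodes are deleted at the end of the phase.

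\paragraph{Clusters.}
Apply Lemma~\ref{lem:expander}. For a cluster $C$, let $W$ be the set of nodes $v\in C$ that are not low and have $\deg_C(v)\ge\deg(v)/2$. Call $C$ \emph{large} if $\vol(W)\ge d^2/16$, and \emph{small} otherwise. All large clusters perform the next two steps in parallel.

\paragraph{Gathering edges.}
A node $u\in V$ is \emph{heavy} for $C$ if it has at least $\deg(u)/\theta$ neighbors in $W$, and \emph{light} otherwise. A node of $W$ is \emph{good} if it has at most $\theta$ light neighbors, and \emph{bad} otherwise.

Each heavy node splits its incident edges evenly among its neighbors in $W$ and sends them. Each good node sends the list of its light neighbors to each of them, and learns from their replies which pairs of them are adjacent. An edge carries these messages only for the clusters of its two endpoints, so this takes $O(\theta)$ rounds.

Let $F$ consist of the edges that the nodes of $W$ have received, together with their own incident edges. Each $v\in W$ holds $O(\sqrt n\deg(v))$ of them.

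We claim that $F$ contains every clique through a good node $v$. An edge of such a clique is incident to $v$, or has a heavy endpoint, or joins two light neighbors of $v$. In each case it belongs to $F$.

\paragraph{Solving the cluster problem.}
Each $v\in W$ simulates $\lfloor\deg(v)/d\rfloor\ge1$ processors and divides its edges evenly among them. Their total number $P$ satisfies
\[
\vol(W)/(2d)\le P\le\vol(W)/d .
\]
Also $d^2/16\le\vol(W)\le2m$ and $m\le\min\{n^2,16nd\}$. These inequalities show that we have an instance of the cluster problem.

To set it up, the cluster elects a leader in $W$, which collects the names and degrees of all nodes of $W$. This list is spread to $W$ by doubling the number of informed nodes in each step. Every node of $W$ has $\deg_C(v)>d/2$, so this takes $\tilde O(1+n/d)=\tilde O(\sqrt n)$ rounds.

Since $\deg_C(v)\ge\deg(v)/2$ on $W$, Lemma~\ref{lem:expander} performs an exchange of load $L$ in $\tilde O(1+L/d)$ rounds. So the cluster problem is solved in $\tilde O(t)$ rounds. We then delete every edge inside $W$ that has a good endpoint. A $p$-clique through such an edge lies in $F$ and has two nodes in $W$, so if one exists, some node has accepted.

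\paragraph{The remaining edges.}
Each remaining edge is of one of the following kinds.
\begin{enumerate}
\item It touches a low node. Then $d=m/(16n)$, so there are at most $nd=m/16$ such edges.
\item It joins two clusters. There are at most $m/16$ such edges.
\item It touches a node $v$ with $\deg_C(v)<\deg(v)/2$, where $C$ is the cluster of $v$. The degrees of these nodes sum to at most four times the number of edges between clusters, that is, to at most $m/4$.
\item It lies inside the set $W$ of a small cluster. As $|W|\le\vol(W)/d$, this cluster has at most $\vol(W)^2/(2d^2)\le\vol(W)/32$ such edges.
\item It joins two bad nodes of a large cluster. The light nodes have at most $2m/\theta$ neighbors in $W$ in total, counted with multiplicity. Hence the cluster has at most $2m/\theta^2\le d/32$ bad nodes, and at most $d^2/2048\le\vol(W)/32$ such edges.
\end{enumerate}
The sets $W$ are disjoint, so the last two kinds contribute at most $m/16$ edges in total. At most $7m/16<m/2$ edges remain.
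\end{proof}

\subsection{Solving the Cluster Problem}

\begin{lemma}\label{lem:cluster}
For every odd $p\ge5$ there is an $\eps>0$ such that $\Delta=n^{1-2/p-\eps/4}$ is at least $\sqrt n$, and the cluster problem can be solved w.h.p.\ at cost $\tilde O(\Delta)$ for all $d\ge\Delta$.
\end{lemma}

\begin{proof}
Let $\delta=1/(4p)$. Records will be ordered pairs of nodes. Let $\eps\le\delta/3$ be the smaller of the constants that Lemma~\ref{lem:lists} gives for $h=p$ and for $h=p-2$, with $c=2$. Put
\[
T=n^{1-2/p},\qquad\nu=n^{\eps/8},\qquad\alpha=n^{1/p}=n^{4\delta},\qquad\beta=\sqrt{P/T}.
\]
Then $\Delta=T/\nu^2$ and $\beta^2\alpha^{p-2}=P$. The bounds on $P$ give $\beta=O(\alpha)$ and $\beta\nu=\Omega(1)$. Since $T\ge n^{3/5}$ and $\delta\le1/20$, we also have
\begin{equation}\label{eq:slack}
\Delta\ge\sqrt n,\qquad d\Delta\ge n,\qquad dT\,n^{-2\delta}\ge n .
\end{equation}

For $1\le i<j\le p$, let $F_{ij}$ be the set of ordered pairs $(u,u')$ with $\{u,u'\}\in F$, where we also require $u\in W$ if $i\le2$. Then
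\[
|F_{ij}|=O(Pd)\ \text{ for }i\le2,\qquad|F_{ij}|=O(nd)\ \text{ for }i\ge3 .
\]
Call $(u_1,\dots,u_p)$ a \emph{witness} if $(u_i,u_j)\in F_{ij}$ for all $i<j$. Every witness is a $p$-clique of $F$, and every $p$-clique of $F$ with two nodes in $W$ can be ordered as a witness. We describe a trial that never accepts when there is no witness, and accepts with probability at least $1/2$ when there is one. Repeating it $O(\log n)$ times proves the lemma.

\paragraph{Parameters.}
We apply Lemma~\ref{lem:lists} to a set $I$ of $h$ positions. A cluster with few processors cannot afford to split positions $1$ and $2$ as finely as the lemma requires. In that case we leave them out of $I$, using the fact that $p-2$ is also odd and at least $3$. Let $a$ and $R$ be the integers that the lemma gives for the chosen $h$.
\begin{itemize}
\item \emph{Case 1: $\beta\ge n^\delta$.} Let $I=[p]$, $h=p$, $\mu=R^{1/h}$, and $b_1=b_2=\lceil\beta/\mu\rceil$.
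\item \emph{Case 2: $\beta<n^\delta$.} Let $I=\{3,\dots,p\}$, $h=p-2$, $\mu=(R\nu^2)^{1/h}$, and $b_1=b_2=\lceil\beta\nu\rceil$.
\end{itemize}
In both cases let $b_i=\lceil\alpha/\mu\rceil$ for $i\ge3$.

We have $1\le\mu\le a\nu\le\alpha$, and in Case~1 also $\mu\le a\le\beta$. So all the quantities being rounded are $\Omega(1)$, and in both cases
\[
R\,b_1\cdots b_p=O(\beta^2\alpha^{p-2})=O(P).
\]
We can therefore give each box $J\in[b_1]\times\dots\times[b_p]$ its own group of $R$ processors, with each real processor playing $O(1)$ roles.

\paragraph{Lists.}
One processor chooses independent uniformly random maps $\phi_i:V\to[b_i]$ for $i\in[p]$ and $\psi_i:V\to[a]$ for $i\in I$. It spreads them by doubling, at cost $\tilde O(1+n/d)$.

Call a pair $\{i<j\}$ \emph{coded} if $i,j\in I$, and \emph{plain} otherwise. Split $F_{ij}$ into lists as follows.
\begin{itemize}
\item For a coded pair, group the records $(u,u')$ by $(\phi_i(u),\psi_i(u),\phi_j(u'),\psi_j(u'))$, and truncate each list to $\Lambda=\lceil C_0\,dT\mu^2/a^2\rceil$ records.
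\item For a plain pair, group them by $(\phi_i(u),\phi_j(u'))$, and truncate each list to $\lceil C_0\,d\Delta\rceil$ records.
\end{itemize}
Here $C_0$ is a large constant. By \eqref{eq:slack}, both caps are at least $C_0n$. In particular $\Lambda\ge R$.

Fix a witness $(u_1,\dots,u_p)$ and a pair $i<j$. At most $2n$ records of $F_{ij}$ have first entry $u_i$ or second entry $u_j$. Every other record falls into the list of $(u_i,u_j)$ with probability $1/(a^2b_ib_j)$ if the pair is coded, and $1/(b_ib_j)$ if it is plain. The expected number of these other records in the list is bounded as follows.
\begin{itemize}
\item For a coded pair with $i\ge3$, it is $O(nd/\alpha^2)\cdot\mu^2/a^2=O(dT\mu^2/a^2)$.
\item A coded pair with $i\le2$ occurs only in Case~1. As $\beta=O(\alpha)$, the expectation is $O(Pd/\beta^2)\cdot\mu^2/a^2=O(dT\mu^2/a^2)$.
\item For the plain pair $\{1,2\}$ in Case~2, it is $O(Pd/(\beta\nu)^2)=O(d\Delta)$.
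\item For a plain pair with $i\le2<j$ in Case~2, we use $b_j\ge\alpha/(a\nu)$. The expectation is
\[
O\big(Pd/(\beta\nu b_j)\big)=O(dT\beta a/\alpha)=O(dTn^{-2\delta})=O(d\Delta).
\]
\end{itemize}
So each of the $\binom p2$ lists of the witness has expected size $O(1/C_0)$ times its cap. By Markov's inequality, for large enough $C_0$, with probability at least $1/2$ none of them is truncated.

\paragraph{Delivering the lists.}
A list for the pair $\{i,j\}$ \emph{belongs to} the box $J$ if its $\phi$-values are $(J_i,J_j)$. Each box has $O(a^2)$ coded lists, which we spread over its group with $O(1)$ lists per processor. It has $O(1)$ plain lists, which every processor of the group receives. So each processor needs $O(1)$ lists.

To build the lists, each processor turns each edge it holds into $O(1)$ keys of the form (name of list, record). The keys are sorted across the processors by Batcher's network, with each comparator replaced by a merge-and-split step~\cite[Section 5.3.4]{Knuth}. This takes $O(\log^2n)$ exchanges of load $O(d\sqrt n)$. Duplicates are now consecutive and are removed. Prefix sums then give each record its rank within its list, in $O(\log n)$ further exchanges.

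The records within the cap are sent to the first processor that needs their list. Each list is then copied by doubling to all other processors that need it. These $O(\log n)$ exchanges have load $O(d\sqrt n+d\Delta+\Lambda)$.

\paragraph{Counting witnesses.}
Each group applies Lemma~\ref{lem:lists} to its coded lists, indexed by their $\psi$-values. Let $\Psi(\sigma)=0$ unless there are nodes $(u_i)_{i\in I}$ with $\sigma_{\{i,j\}}=(u_i,u_j)$ for every coded pair. If there are such nodes, define $\Psi(\sigma)$ as follows.
\begin{itemize}
\item In Case~1, $\Psi(\sigma)=1$.
\item In Case~2, $\Psi(\sigma)$ is the number of choices of $(u_1,u_2)$ for which $(u_i,u_j)$ lies in the group's plain list for every plain pair $\{i<j\}$.
\end{itemize}
All processors of the group know $\Psi$. The value $Z$ is the number of witnesses all of whose records lie in the truncated lists of the box. The group accepts if $Z>0$. Thus the trial has the promised behavior.

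\paragraph{Complexity.}
In both cases $\mu^2\le R^{2/h}\nu^2$, and $n^{-\eps}=\nu^{-8}$. The load in Lemma~\ref{lem:lists} is therefore
\[
O\big(\Lambda a^2R^{-2/h}n^{-\eps}\big)=O(dT\nu^{-6})=O(d\Delta).
\]
By the last claim of that lemma, $\Lambda=O(d\Delta)$ as well. A trial consists of $\polylog(n)$ exchanges of load $O(d\Delta)$, so it costs $\tilde O(\Delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:congest}]
Lemmas~\ref{lem:reduction} and~\ref{lem:cluster} give an algorithm with $\tilde O(n^{1-2/p-\eps/4})$ rounds. Take $\eps_p=\eps/5$.
\end{proof}

\section{Circuit-Complexity Barrier to Proving an $\Omega(n^{1/2+\eps})$-Round Lower Bound}\label{sec:barrier}

Lemma~\ref{lem:reduction} holds for every $p$, and its overhead is only $\tilde O(\sqrt n)$. The corresponding step in~\cite{CFLLO22} takes $\tilde O(n^{3/5})$ rounds. Our improvement comes from comparing the number of bad nodes of each cluster with the volume of that same cluster.

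In Theorem~\ref{th:barrier}, the input of a circuit is a list of $N$ pairs of $\lceil\log_2N\rceil$-bit node names. Repeated pairs and loops are allowed and are ignored.

\begin{proof}[Proof of Theorem~\ref{th:barrier}]
Suppose that the circuits exist for some $\zeta<\eps/5$. We solve the cluster problem for all $d\ge\Delta=\sqrt n$.

Pad with loops so that every processor holds the same number of pairs, which is $\Theta(d\sqrt n)$ and at least $d\sqrt n$. The total number of pairs is $N=\Theta(Pd\sqrt n)$, so $n\le N=O(n^{5/2})$.

Take the circuit for lists of $N$ edges. Assign each input bit to the processor that holds it, and divide the gates evenly among the processors. Each processor is then incident to $O(N^{1+\zeta}/P)=O(d\sqrt n\,N^\zeta)$ wires. Evaluating the circuit one layer at a time takes $O(N^\zeta)$ exchanges of that load. This decides whether $F$ has a $p$-clique, at cost
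\[
O(\sqrt n\,N^{2\zeta})=O(n^{1/2+5\zeta}).
\]
By Lemma~\ref{lem:reduction}, $K_p$-detection takes $\tilde O(n^{1/2+5\zeta})$ rounds. This contradicts the assumed lower bound.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ALPPW26} J. Alman, B. Li, N. Pant, K. Pratt, and R. Williams. Finding hypercliques faster than brute force. arXiv:2611.05082, 2026.
\bibitem{AV26} J. Alman and V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. Preprint, 2026.
\bibitem{BF90} D. Beaver and J. Feigenbaum. Hiding instances in multioracle queries. In \emph{STACS}, 1990.
\bibitem{Survey} K. Censor-Hillel. Distributed subgraph finding: Progress and challenges. arXiv:2203.06597, revision of September 2025.
\bibitem{CCGL21} K. Censor-Hillel, Y.-J. Chang, F. Le Gall, and D. Leitersdorf. Tight distributed listing of cliques. In \emph{SODA}, 2021. arXiv:2011.07405.
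\bibitem{CFLLO22} K. Censor-Hillel, O. Fischer, F. Le Gall, D. Leitersdorf, and R. Oshman. Quantum distributed algorithms for detection of cliques. In \emph{ITCS}, 2022. arXiv:2201.03000.
\bibitem{CKKLPS19} K. Censor-Hillel, P. Kaski, J. H. Korhonen, C. Lenzen, A. Paz, and J. Suomela. Algebraic methods in the congested clique. \emph{Distributed Computing}, 32(6):461--478, 2019.
\bibitem{CS19} Y.-J. Chang and T. Saranurak. Improved distributed expander decomposition and nearly optimal triangle enumeration. In \emph{PODC}, 2019.
\bibitem{CK20} A. Czumaj and C. Konrad. Detecting cliques in CONGEST networks. \emph{Distributed Computing}, 33(6):533--543, 2020.
\bibitem{DW26} Y. Danieli and T. Waizer. A nearly logarithmic lower bound for triangle detection in CONGEST. arXiv:2612.20743, 2026.
\bibitem{DLP12} D. Dolev, C. Lenzen, and S. Peled. ``Tri, tri again'': Finding triangles and small subgraphs in a distributed setting. In \emph{DISC}, 2012.
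\bibitem{DKO14} A. Drucker, F. Kuhn, and R. Oshman. On the power of the congested clique model. In \emph{PODC}, 2014.
\bibitem{EFFKO19} T. Eden, N. Fiat, O. Fischer, F. Kuhn, and R. Oshman. Sublinear-time distributed algorithms for detecting small cliques and even cycles. In \emph{DISC}, 2019.
\bibitem{FGKO18} O. Fischer, T. Gonen, F. Kuhn, and R. Oshman. Possibilities and impossibilities for distributed subgraph detection. In \emph{SPAA}, 2018.
\bibitem{GKS17} M. Ghaffari, F. Kuhn, and H.-H. Su. Distributed MST and routing in almost mixing time. In \emph{PODC}, 2017.
\bibitem{ILM20} T. Izumi, F. Le Gall, and F. Magniez. Quantum distributed algorithm for triangle finding in the CONGEST model. In \emph{STACS}, 2020.
\bibitem{Knuth} D. E. Knuth. \emph{The Art of Computer Programming, Volume 3: Sorting and Searching}. Addison-Wesley, second edition, 1998.
\bibitem{Lenzen13} C. Lenzen. Optimal deterministic routing and sorting on the congested clique. In \emph{PODC}, 2013.
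\bibitem{NP85} J. Ne\v{s}et\v{r}il and S. Poljak. On the complexity of the subgraph problem. \emph{Commentationes Mathematicae Universitatis Carolinae}, 26(2):415--419, 1985.
\bibitem{Pan78} V. Ya. Pan. Strassen's algorithm is not optimal: Trilinear technique of aggregating, uniting and canceling for constructing fast algorithms for matrix operations. In \emph{FOCS}, 1978.
\bibitem{PRS97} P. Pudl\'ak, V. R\"odl, and J. Sgall. Boolean circuits, tensor ranks, and communication complexity. \emph{SIAM Journal on Computing}, 26(3):605--633, 1997.
\bibitem{YZ23} H.-H. H. Yu and Y. Zhao. Joints tightened. arXiv:1911.08605, 2019.
\bibitem{YLRKSA19} Q. Yu, S. Li, N. Raviv, S. M. M. Kalan, M. Soltanolkotabi, and A. S. Avestimehr. Lagrange coded computing: Optimal design for resiliency, security, and privacy. In \emph{AISTATS}, 2019.
\end{thebibliography}

\end{document}
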